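\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,stmaryrd}
\usepackage[square]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HA}{{\sf HA}}
\newcommand{\PA}{{\sf PA}}
\newcommand{\CZF}{{\sf CZF}}
\newcommand{\IZF}{{\sf IZF}}
\newcommand{\IPC}{{\sf IPC}}
\newcommand{\iGL}{{\sf iGL}}
\newcommand{\iGLH}{{\sf iGLH}}
\newcommand{\T}{{\sf T}}
\newcommand{\Base}{{\sf B}}
\newcommand{\Split}{{\sf Split}_{\T}}
\newcommand{\IP}{{\sf IP}_\beta}
\newcommand{\parb}{{\sf parb}}
\newcommand{\Fam}{\mathfrak F}
\newcommand{\PP}{\mathcal P}
\newcommand{\pce}{\preccurlyeq}
\newcommand{\R}{\sqsubset}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\pres}{\rhd_{\T}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\val}[1]{\llbracket #1\rrbracket}
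\newcommand{\dn}{{\downarrow}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{On the Provability Logic of $\CZF$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the provability logic of constructive Zermelo--Fraenkel set theory $\CZF$. It is the logic $\iGLH$ that Mojtahedi obtained for Heyting Arithmetic. Assuming $\Sigma_1$-soundness, the logic stays the same when one adds any combination of Full Separation, Powerset, the Regular Extension Axiom, and countable, dependent and relativized dependent choice. For all these theories completeness is \emph{uniform}: one interpretation witnesses every non-theorem. These results, and Mojtahedi's theorem itself, are derived from a general completeness theorem for theories that are verifiably closed under a single inference rule.
\end{abstract}
\tableofcontents

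\section{Introduction}
The provability logic of a theory $\T$ consists of the modal formulas that $\T$ proves under every interpretation of the atoms, when $\Box$ is read as provability in $\T$. For Peano Arithmetic $\PA$, \citep{Solovay} showed that this logic is ${\sf GL}$. Solovay's theorem is robust: it holds for all sufficiently strong $\Sigma_1$-sound classical theories, including the usual set theories. It is also uniform: by a refinement due to Artemov, Avron, Boolos, Montagna and Visser, a single interpretation suffices. See \citep{ArtBek} for both facts.

The intuitionistic case has mostly been studied for Heyting Arithmetic $\HA$, whose provability logic records the admissible rules that $\HA$ can verify. Visser and de Jongh organized these rules by means of $\Sigma_1$-preservativity \citep{Visser02,Iemhoff03}. The $\Sigma_1$-provability logic of $\HA$ was found in \citep{AM}, with a second proof in \citep{VZ}. Finally, \citep{PLHA} proved that the provability logic of $\HA$ is a decidable logic $\iGLH$, by a propositional reduction to the $\Sigma_1$ case.

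For constructive set theories, the literature has concentrated on non-modal questions. The disjunction property and Church's rule for $\CZF$ and many extensions are proved in \citep{R05,R08}. The propositional admissible rules of $\CZF$ are treated in \citep{Passmann}, and independence of premise in \citep{FNR,Uftring}. The survey \citep{IP} poses the problem of determining the provability logics of constructive and intuitionistic set theories.

In this paper, we extend Mojtahedi's theorem to these theories, in uniform form. Let $\Fam$ be the family of theories obtained from $\CZF$ by adding any selection of
\begin{center}
Full Separation,\quad Powerset,\quad ${\sf REA}$,\quad ${\sf AC}_\omega$,\quad ${\sf DC}$,\quad ${\sf RDC}$,
\end{center}
and any primitive recursive set of arithmetical $\Pi_2$-sentences. The \emph{height} of $\T$ is the least $n$ with $\T\vdash\Box_\T^n\bot$, and is $\infty$ if there is no such $n$. Every $\Sigma_1$-sound theory has infinite height. Put $\iGLH_n:=\iGLH+\Box^n\bot$ and $\iGLH_\infty:=\iGLH$.

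\begin{theorem}\label{main}
Let $\T\in\Fam$ be consistent and of height $n\leq\infty$. Then the provability logic of $\T$ is $\iGLH_n$. Moreover, there is a single interpretation $\alpha$ such that for every modal formula $A$,
\[ \T\vdash\alpha(A)\quad\text{iff}\quad \iGLH_n\vdash A. \]
\end{theorem}

The proof has two parts. The first is a general theorem (Theorem~\ref{compl}): every consistent theory of height $n$ that is verifiably closed under what we call the \emph{splitting rule} has provability logic $\iGLH_n$. This rule is equivalent to two of the preservativity principles of Visser and de Jongh. Thus the principles that give soundness already imply completeness. Since $\HA$ is such a theory, the main theorem of \citep{PLHA} is a special case. We use neither that theorem nor its $\Sigma_1$ version.

Several ideas in the first part are borrowed. The use of projectivity and the initial assignment in Section~\ref{sec-subst} come from \citep{PLHA}. The substitutions are those of \citep{Ghilardi}, and Section~\ref{sec-closed} adapts the canonical models and tight predecessors of \citep{Iemhoff01,Iemhoff03}. Our Solovay function has two kinds of moves, as in \citep{AM,VZ}. However, it needs no auxiliary provability predicate. It follows instructions read off from the proofs that it finds, in the spirit of \citep{Woodin}.

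The second part shows that every $\T\in\Fam$ is verifiably closed under the splitting rule. For $\HA$ this is done with the translations of de Jongh and Friedman, which add a fixed sentence as a disjunct to atomic formulas. Without Full Separation that sentence need not have a truth value, and the usual verification of Bounded Separation breaks down. We overcome this by forcing with a class of conditions built from the truth values that imply the sentence. Rathjen's realizability with truth then supplies the required $\Sigma_1$-sentences.

\subsection*{Road map}
Section~\ref{sec-prelim} fixes the logics, introduces the splitting rule, proves soundness, and states the theorem of Rathjen that we need. Section~\ref{sec-cert} attaches a finite object, called a certificate, to every non-theorem of $\iGLH$. Section~\ref{sec-compl} turns certificates into interpretations. Section~\ref{sec-set} establishes the splitting rule for $\Fam$ and concludes Theorem~\ref{main}.

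\section{Preliminary definitions and facts}\label{sec-prelim}
This section defines $\iGLH$ (Section~\ref{sec-logics}), interpretations (Section~\ref{sec-theories}) and splitting theories (Section~\ref{sec-split}). The set-theoretic background is in Section~\ref{sec-background}.

\subsection{Propositional language and logics}\label{sec-logics}
Modal formulas are built with $\wedge,\vee,\to,\bot,\Box$ from two kinds of atoms, \emph{variables} and \emph{parameters}. As in \citep{PLHA}, parameters stand for $\Sigma_1$-sentences, and $\parb$ is the set consisting of $\bot$, the parameters and the boxed formulas. The parameter-free formulas give provability logic in the ordinary sense.

The logic $\iGL$ extends $\IPC$ by necessitation and the axioms
\[ \Box(A\to B)\to(\Box A\to\Box B),\qquad \Box A\to\Box\Box A,\qquad \Box(\Box A\to A)\to\Box A,\qquad p\to\Box p, \]
where $p$ is a parameter. Let $\rhd$ be the least relation on modal formulas satisfying:
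\begin{itemize}
\item[Ax:] $A\rhd B$ if $\iGL\vdash A\to B$.
\item[Le:] $A\rhd\Box A$.
\item[V:] $(B\to\bigvee_{i=k+1}^{k+l}E_i)\rhd\bigvee_{i=1}^{k+l}E_i'$, where $B=\bigwedge_{i=1}^k(E_i\to F_i)$. Here $E_i':=E_i$ if $E_i\in\parb$, and $E_i':=B\to E_i$ otherwise.
\item[Cut:] If $A\rhd B$ and $B\rhd C$, then $A\rhd C$.
\item[Conj:] If $A\rhd B$ and $A\rhd C$, then $A\rhd B\wedge C$.
\item[Disj:] If $A\rhd C$ and $B\rhd C$, then $A\vee B\rhd C$.
\item[Mont:] If $A\rhd B$ and $E\in\parb$, then $(E\to A)\rhd(E\to B)$.
\end{itemize}
The logic $\iGLH$ is $\iGL$ with the additional axioms $\Box A\to\Box B$ for $A\rhd B$. In \citep{PLHA} these axioms are first defined through a preservativity relation, which is then shown to coincide with $\rhd$ (Section 3.5 there). We take the calculus as the definition.

A \emph{modal theory} is a set of formulas that includes $\iGLH$ and is closed under modus ponens. Thus $\iGLH_n$ is the least modal theory containing $\Box^n\bot$. A modal theory is \emph{prime} if it omits $\bot$ and contains a disjunct of each of its disjunctions. It is \emph{closed} if it contains $B$ whenever it contains some $A$ with $A\rhd B$.

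\subsection{Theories and interpretations}\label{sec-theories}
By a \emph{theory} we mean an intuitionistic first-order theory $\T$ with a primitive recursive axiom set and a fixed interpretation of $\HA$, verified in $\PA$. We identify arithmetical formulas with their translations. We let $\HA$ have symbols for the primitive recursive functions, so $\Sigma_1$- and $\Pi_2$-sentences have an equation as matrix. Conjunctions and disjunctions of $\Sigma_1$-sentences are counted as $\Sigma_1$, and implications between them as $\Pi_2$. The letters $\sigma,\tau,\rho$ denote $\Sigma_1$-sentences. Each $\rho$ is, provably in $\HA$, the halting statement of a program computed from $\rho$. We say that $\rho$ has \emph{appeared by stage $k$} if this program halts within $k$ steps.

An \emph{interpretation} $\alpha$ maps variables to sentences of $\T$ and parameters to $\Sigma_1$-sentences. It commutes with the connectives, and $\alpha(\Box A):=\Box_\T\alpha(A)$. The \emph{provability logic} of $\T$ is the set of $A$ with $\T\vdash\alpha(A)$ for all $\alpha$. It includes $\iGL$, by L\"ob's derivability conditions and provable $\Sigma_1$-completeness.

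We say that $\T$ \emph{defines propositional truth} if there is a formula ${\sf Tr}$ with $\T\vdash{\sf Tr}(\ulcorner\psi\urcorner)\lr\psi$ for every propositional combination $\psi$ of $\Sigma_1$-sentences. Every extension of $\CZF$ does so, since $\CZF$ defines the truth value of $\psi$, a subset of $\{0\}$, by recursion on $\psi$.

\subsection{The splitting rule}\label{sec-split}
Throughout the paper, $\kappa$ abbreviates a disjunction $\tau\vee\varphi_1\vee\dots\vee\varphi_m$, where $m\geq0$ and the $\varphi_i$ are arbitrary sentences of $\T$.

\begin{definition}
$\Split$ is the $\Pi_2$-sentence expressing the following. For all $\sigma$, $\kappa$ and all sentences $\gamma$, if
\[ \T\vdash\sigma\to((\kappa\to\gamma)\to\kappa), \]
then there are $\Sigma_1$-sentences $\rho_1,\dots,\rho_m$ with
\[ \T\vdash\sigma\to\tau\vee\rho_1\vee\dots\vee\rho_m \qquad\text{and}\qquad \T\vdash\rho_i\to(\gamma\to\varphi_i)\quad(1\leq i\leq m). \]
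The theory $\T$ is \emph{splitting} if $\Split$ is true and provable in $\T$.
\end{definition}

Put $\Base:=\PA+\Split$. The negative translation and Friedman's translation preserve $\Pi_2$-axioms, so $\Base$ is $\Pi_2$-conservative over $\HA+\Split$ \citep{Friedman}. Hence, for splitting $\T$,
\begin{equation}\label{transfer}
\text{every $\Pi_2$-theorem of $\Base$ is true and provable in $\T$.}
\end{equation}
Write $\varphi\pres\psi$ if $\T\vdash\sigma\to\varphi$ implies $\T\vdash\sigma\to\psi$ for every $\sigma$. This is $\Sigma_1$-preservativity. The soundness argument is that of Visser and de Jongh.

\begin{theorem}[\textbf{Soundness}]\label{sound}
The provability logic of a splitting theory of height $n$ includes $\iGLH_n$.
\end{theorem}
\begin{proof}
We show by induction that $A\rhd B$ implies $\Base\vdash\alpha(A)\pres\alpha(B)$. Taking $\sigma=\top$ and using \eqref{transfer} then gives $\T\vdash\alpha(\Box A\to\Box B)$, which suffices.

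Ax, Cut and Conj are immediate. For Mont, replace $\sigma$ by $\sigma\wedge\alpha(E)$. For Le, use $\T\vdash\sigma\to\Box_\T\sigma$. Disj is item (i) of Lemma~\ref{pres}. For V, let $\gamma:=\alpha(B)$, let $\tau$ be the disjunction of the $\alpha(E_i)$ with $E_i\in\parb$, and let the $\varphi_j$ be the remaining $\alpha(E_i)$, where $1\leq i\leq k+l$. Then $\kappa\to\gamma$ implies $\gamma$. So the interpretation of the left side of V implies $(\kappa\to\gamma)\to\kappa$, and item (ii) applies.
\end{proof}

\begin{lemma}\label{pres}
Provably in $\PA$, $\Split$ holds iff the following hold for all sentences involved:
\begin{itemize}
\item[(i)] if $\varphi\pres\chi$ and $\psi\pres\chi$, then $\varphi\vee\psi\pres\chi$;
\item[(ii)] $((\kappa\to\gamma)\to\kappa)\pres\tau\vee\bigvee_i(\gamma\to\varphi_i)$.
\end{itemize}
\end{lemma}
\begin{proof}
$\Split$ gives (ii) directly, and its case $\tau=\bot$, $\gamma=\top$ gives (i).

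Conversely, assume (i), (ii) and the premise of the rule. Call $k$ a \emph{candidate} if it codes $\Sigma_1$-sentences $\rho_1,\dots,\rho_m$ together with proofs of $\rho_i\to(\gamma\to\varphi_i)$. Its \emph{value} is $\tau\vee\bigvee_i\rho_i$. By diagonalization, let $\chi\in\Sigma_1$ say: some candidate $k$ has a true value, and no number below $k$ is a proof of $\sigma\to\chi$.

Suppose $\T\nvdash\sigma\to\chi$. Then every value provably implies $\chi$. Hence $\tau\pres\chi$ and $(\gamma\to\varphi_i)\pres\chi$ for all $i$. By (i) and (ii), $\T\vdash\sigma\to\chi$ after all. So $\sigma\to\chi$ has a proof $k_0$, and $\chi$ provably implies the disjunction of the values of the candidates $k\leq k_0$. For each $i$, take the disjunction of the $\rho_i$ of these candidates.
\end{proof}

\subsection{Set theories and realizability with truth}\label{sec-background}
We use the axioms as listed in \citep[Section 2]{FNR}. Write $\psi[a,b]$ for $\forall x\in a\,\exists y\in b\,\psi\wedge\forall y\in b\,\exists x\in a\,\psi$. Then $\CZF$ has Extensionality, Pairing, Union, Infinity, Set Induction, Bounded Separation and
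\begin{align*}
\text{Strong Collection:}\quad&\forall x\in a\,\exists y\,\psi(x,y)\to\exists b\,\psi[a,b],\\
\text{Subset Collection:}\quad&\exists c\,\forall u\,\big(\forall x\in a\,\exists y\in b\,\psi(x,y,u)\to\exists d\in c\,\psi[a,d]\big).
\end{align*}
Adding Full Separation and Powerset gives $\IZF$. An inhabited transitive set $Z$ is \emph{regular} if for every $a\in Z$ and every relation $R$ with $\forall x\in a\,\exists y\in Z\,R(x,y)$, there is $b\in Z$ with $R[a,b]$. By Strong Collection this extends to class relations. A regular set containing $2$ is closed under pairs. ${\sf REA}$ says that every set is included in a regular set. ${\sf AC}_\omega$ is countable choice, ${\sf DC}$ is dependent choice on sets, and ${\sf RDC}$ is dependent choice on classes. We freely use definitions by $\in$-recursion and inductive definitions of classes, which are available in $\CZF$ \citep{AR}.

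Realizability with truth relates natural numbers to formulas whose parameters come from a class of \emph{r-names}. Every r-name $c$ has an underlying set $c^\circ$. For every set $y$, the pair $\pair{y,\emptyset}$ is an r-name with underlying set $y$. The formula $\psi^\circ$ results from $\psi$ by replacing each parameter $c$ by $c^\circ$. Provably in $\CZF$:
\begin{itemize}
\item[(R1)] If $\psi$ has a realizer, then $\psi^\circ$ holds.
\item[(R2)] Nothing realizes $c\in\pair{y,\emptyset}$.
\item[(R3)] A realizer of a conjunction is a pair of realizers. A realizer of a disjunction selects a disjunct and provides a realizer of it.
\item[(R4)] $f$ realizes $\psi\to\chi$ iff $\psi^\circ\to\chi^\circ$ holds and the $f$-th partial recursive function maps every realizer of $\psi$ to a realizer of $\chi$.
\item[(R5)] $f$ realizes $\forall x\,\psi$ (resp.\ $\exists x\,\psi$) iff $f$ realizes $\psi(c)$ for every (resp.\ some) r-name $c$.
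\end{itemize}

\begin{theorem}[Rathjen]\label{rathjen}
Let $\T\in\Fam$ have no additional $\Pi_2$-axioms. From a $\T$-proof of a sentence $\psi$ one effectively obtains a closed application term $t$ and a $\T$-proof that $t$ is defined and realizes $\psi$.
\end{theorem}
\begin{proof}
See \citep[Theorems 6.1 and 7.2]{R05} and \citep[Theorem 7.4]{R08}. The definitions and the theorem are restated in \citep{FNR}.
\end{proof}
The construction is a primitive recursion on derivations, so $\PA$ verifies Theorem~\ref{rathjen}.

\section{Finite certificates}\label{sec-cert}
This section is purely propositional. Its result is Theorem~\ref{cert}.

A \emph{frame} is a finite tree $(W,\leq)$ with root $r$, each of whose edges is marked \emph{plain} or \emph{modal}. Accordingly we speak of plain and modal children. For $w\leq v$, write $w\pce v$ if the path from $w$ to $v$ has no modal edge, and $w\R v$ otherwise.

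Take a propositional letter $s_w$ for each $w\in W$. Non-modal formulas in these letters are \emph{$W$-formulas}. Let $\Lambda$ be the conjunction of $s_v\to s_w$ for $w\leq v$, and of $\neg(s_w\wedge s_v)$ for incomparable $w,v$. A \emph{labelled model} is an intuitionistic Kripke model with a monotone map $\ell$ into $W$, such that $x\Vdash s_w$ iff $w\leq\ell(x)$. These are exactly the Kripke models of $\Lambda\wedge s_r$. Let $K_v$ be the labelled model on $\{u:v\pce u\}$, ordered by $\pce$, with $\ell(u)=u$.

Fix a finite set $\Phi$ of modal formulas that contains $\bot$ and is closed under subformulas. Suppose that sets $t_w\subseteq\Phi\setminus\{\bot\}$ are given for $w\in W$. An \emph{assignment} $\theta$ maps the variables in $\Phi$ to $W$-formulas. We extend it to $\Phi$ by putting
\[ \theta(B):=\bigvee\{s_w:B\in t_w\}\quad\text{for }B\in\parb, \]
and letting it commute with $\wedge,\vee,\to$.

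\begin{definition}
A \emph{certificate} over $\Phi$ consists of a frame, sets $t_w$ and an assignment $\theta$, such that for all $w,v\in W$:
\begin{itemize}
\item[(C1)] If $w\leq v$, then $t_w\cap\parb\subseteq t_v$.
\item[(C2)] For $B\in\Phi$, we have $K_w,w\Vdash\theta(B)$ iff $B\in t_w$.
\item[(C3)] If $\Box B\in t_w$ and $w\R v$, then $\IPC\vdash\Lambda\wedge s_v\to\theta(B)$.
\item[(C4)] If $\Box B\in\Phi\setminus t_w$, then $B\notin t_u$ for some modal child $u$ of $w$.
\end{itemize}
\end{definition}
Being a certificate is a primitive recursive property.

\begin{theorem}\label{cert}
For every prime modal theory $Q$, there is a certificate over $\Phi$ with $t_r=Q\cap\Phi$.
\end{theorem}
The remainder of the section proves this theorem.

\subsection{Closed theories}\label{sec-closed}
\begin{lemma}\label{core}
Let $\Gamma\subseteq Q$, where $\Gamma$ is closed and $Q$ is prime. There is a closed prime $\Delta$ with $\Gamma\subseteq\Delta\subseteq Q$ and $\Delta\cap\parb=Q\cap\parb$.
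\end{lemma}
\begin{proof}
Let $\Delta$ be maximal among the closed theories between $\Gamma$ and $Q$. By Ax, Cut and Conj,
\[ \Delta[A]:=\{C: D\wedge A\rhd C\text{ for some }D\in\Delta\} \]
is a closed theory including $\Delta\cup\{A\}$. So $\Delta[A]\subseteq Q$ implies $A\in\Delta$.

Suppose $A\vee A'\in\Delta$ and $A,A'\notin\Delta$. Then there are $D\in\Delta$ and $C,C'\notin Q$ with $D\wedge A\rhd C$ and $D\wedge A'\rhd C'$. By Disj, $C\vee C'\in\Delta\subseteq Q$, a contradiction. Hence $\Delta$ is prime.

Let $E\in Q\cap\parb$. If $D\wedge E\rhd C$ with $D\in\Delta$, then Mont gives $D\rhd(E\to C)$, and so $C\in Q$. Thus $\Delta[E]\subseteq Q$ and $E\in\Delta$.
\end{proof}

Define $Y(\Delta):=\{Q\cap\Phi: Q\supseteq\Delta\text{ prime}\}$. The empty intersection of subsets of $\Phi$ is understood to be $\Phi$.

\begin{lemma}\label{tight}
Let $\Delta$ be closed and prime, and let $I$ be an intersection of members of $Y(\Delta)$. There is $t\in Y(\Delta)$ such that:
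\begin{enumerate}
\item $t\subseteq I$;
\item $t\cap\parb=\Delta\cap\Phi\cap\parb$;
\item if $(E\to F)\in I$ and $E\notin t$, then $(E\to F)\in t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $N:=(\Phi\setminus I)\cup((\Phi\cap\parb)\setminus\Delta)$, $C:=\bigvee N$ and $G:=\bigwedge I$. Note that $N\cap\Delta=\emptyset$, since $\Delta\cap\Phi\subseteq I$.

Suppose $((C\to G)\to C)\in\Delta$. Apply V with $B:=\bigwedge_{D\in N}(D\to G)$. As $\Delta$ is prime and disjoint from $N$, there is $D\in N\setminus\parb$ with $(B\to D)\in\Delta$. Then $(G\to D)\in\Delta$, so $D$ lies in every member of $Y(\Delta)$ that includes $I$. Hence $D\in I$, which contradicts $D\in N\setminus\parb$.

So there is a modal theory $Q\supseteq\Delta\cup\{C\to G\}$ that is maximal with $C\notin Q$. It is prime and disjoint from $N$, so $t:=Q\cap\Phi$ satisfies 1 and 2. If $E\notin Q$, then $(E\to C)\in Q$ by maximality, and hence $(E\to G)\in Q$. This gives 3.
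\end{proof}

\subsection{Construction of the frame}
We attach a prime theory $Q_w$ to every node, starting with $Q_r:=Q$, and put $t_w:=Q_w\cap\Phi$. If $r\R w$, we also attach a closed prime $\Delta_w\subseteq Q_w$ with the same $\parb$-formulas as $Q_w$. The children of $w$ are the following.
\begin{itemize}
\item For each $(E\to F)\in\Phi\setminus Q_w$ with $E\notin Q_w$, there is a plain child $v$ with $Q_v\supseteq Q_w\cup\{E\}$ and $F\notin Q_v$. If $\Delta_w$ is defined, obtain $\Delta_v\supseteq\Delta_w$ from Lemma~\ref{core}.
\item Let $\Gamma_w:=\{C:\Box C\in Q_w\}$. It is a closed theory, by the axioms of $\iGLH$. For each $\Box B\in\Phi\setminus Q_w$, L\"ob's axiom gives $(\Box B\to B)\notin\Gamma_w$. So there is a modal child $v$ with $Q_v\supseteq\Gamma_w\cup\{\Box B\}$ and $B\notin Q_v$. Obtain $\Delta_v\supseteq\Gamma_w$ from Lemma~\ref{core}.
\end{itemize}
We have $Q_w\cap\parb\subseteq\Gamma_w$, which gives (C1). Condition (C4) holds by construction. A modal edge strictly increases $t_w\cap\parb$, and a plain edge strictly increases $t_w$. So the tree is finite.

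Let $Y_w:=Y(\Delta_w)$ if $r\R w$, and let $Y_w$ consist of all subsets of $\Phi$ otherwise. Then $t_w\in Y_w$. By Le, $\Delta_w\subseteq\Gamma_w$. So the $\Delta_w$ increase along all edges, and $w\leq v$ implies $Y_v\subseteq Y_w$. Finally,
\begin{equation}\label{boxY}
\text{if $\Box B\in t_w$ and $w\R v$, then $B$ belongs to every member of $Y_v$.}
\end{equation}
Indeed, if a modal edge between $w$ and $v$ starts at $u$, then $B\in\Gamma_u\subseteq\Delta_v$.

\subsection{Construction of the assignment}\label{sec-subst}
Given $\theta$, the \emph{type} of a point $x$ in a labelled model is $\{B\in\Phi:x\Vdash\theta(B)\}$. By (C1), it agrees with $t_{\ell(x)}$ on $\parb$. Call $x$ \emph{good} if every $y\geq x$ has its type in $Y_{\ell(y)}$. The good points are those that force
\[ G_\theta:=\bigwedge_{w\in W}\ \bigwedge_{t\subseteq\Phi,\ t\notin Y_w}\Big(s_w\wedge\bigwedge_{B\in t}\theta(B)\to\bigvee_{B\in\Phi\setminus t}\theta(B)\vee\bigvee_{v>w}s_v\Big). \]
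We begin with the assignment
\[ \theta_0(a):=\bigvee_{w:\,a\in t_w}\Big(s_w\wedge\bigwedge_{v:\,w\R v}\neg s_v\Big). \]
A node $z$ of $K_u$ forces the disjunct for $w$ iff $w\pce z$. Hence $z\Vdash\theta_0(a)$ iff $a\in t_z$. By induction on formulas and the choice of plain children, the type of $z$ is $t_z$. So all nodes of $K_u$ are good.

For a set $V$ of variables in $\Phi$, define
\[ \theta^V(a):=\begin{cases}G_\theta\to\theta(a)&:a\in V,\\ G_\theta\wedge\theta(a)&:a\notin V.\end{cases} \]
In passing from $\theta$ to $\theta^V$, good points keep their types and remain good. A \emph{round} performs this step once for each $V$, in a fixed order. Let the final assignment be the result of $|W|+|\Phi|$ rounds, starting from $\theta_0$. It satisfies (C2), since $\theta_0$ does and the nodes of $K_u$ are good. Condition (C3) follows from \eqref{boxY}, Kripke completeness of $\IPC$, and the next lemma, which therefore completes the proof of Theorem~\ref{cert}.

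\begin{lemma}
After $|W|+|\Phi|$ rounds, every point of every labelled model is good.
\end{lemma}
\begin{proof}
At any moment, let $I(x)$ be the intersection of the types of the good points $y\geq x$. Define
\[ {\rm rk}(x):=|\{v\in W:v\geq\ell(x)\}|+|\Phi\setminus I(x)|. \]
Neither summand increases when $x$ moves up, and neither decreases with time. Since $1\leq{\rm rk}(x)\leq|W|+|\Phi|$, it suffices to show that after $k$ rounds every bad point has rank greater than $k$.

This is clear for $k=0$. Assume it for $k$, and suppose that after round $k+1$ some point $x$ is bad with ${\rm rk}(x)\leq k+1$. Then at each moment of this round, every bad $y\geq x$ has rank exactly $k+1$. Consequently $I:=I(x)$ is constant during the round, and every bad $y\geq x$ has $I(y)=I$ and label $w:=\ell(x)$.

If $r\pce w$, then every type is in $Y_w$, so $x$ is good, a contradiction. Otherwise $I$ is an intersection of members of $Y_w=Y(\Delta_w)$. Take $t\in Y_w$ from Lemma~\ref{tight}, and consider the step from $\theta$ to $\theta^V$, where $V$ is the set of variables belonging to $t$. Below, good and bad refer to $\theta$. We show by induction on $B\in\Phi$ that a bad $y\geq x$ forces $\theta^V(B)$ iff $B\in t$.
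\begin{itemize}
\item For $B\in\parb$, use item 2 of the lemma and $\ell(y)=w$.
\item For a variable $a\in V$ we have $a\in I(y)$, so $y\Vdash G_\theta\to\theta(a)$. For $a\notin V$, use $y\nVdash G_\theta$.
\item Conjunctions and disjunctions are immediate.
\item Let $B=E\to F$. If $B\in t$, then the implication holds at the good points above $y$ because $t\subseteq I$, and at the bad ones by the induction hypothesis. Conversely, if $y\Vdash\theta^V(B)$, then $B\in I(y)=I$. If $E\in t$, then $F\in t$ by the induction hypothesis, so $B\in t$. If $E\notin t$, then $B\in t$ by item 3.
\end{itemize}
Since $t\in Y_w$, the point $x$ is good after this step, a contradiction.
\end{proof}

\section{Provability logic of splitting theories: arithmetical completeness}\label{sec-compl}
This section proves the general completeness theorem.

\begin{theorem}[\textbf{Arithmetical Completeness}]\label{compl}
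Let $\T$ be a consistent splitting theory of height $n\leq\infty$. Then the provability logic of $\T$ is $\iGLH_n$. If $\T$ defines propositional truth, there is one interpretation $\alpha$ such that for all $A$, we have $\T\vdash\alpha(A)$ iff $\iGLH_n\vdash A$.
\end{theorem}

Call a certificate \emph{suitable} if $n=\infty$ or $\Box^n\bot\in t_r$. Fix a set $J$ of suitable certificates. If $\T$ defines propositional truth, $J$ is the set of all of them. Otherwise $J$ is an arbitrary singleton. The following subsections construct from $J$ a function $h$, $\Sigma_1$-sentences $S_w$ and an interpretation $\alpha$. We write $\chi^S$ for the result of substituting $S_w$ for $s_w$ in a $W$-formula $\chi$.

\begin{proof}[Proof of Theorem~\ref{compl}]
Soundness is Theorem~\ref{sound}. Let $\iGLH_n\nvdash A$, and take a prime $Q\supseteq\iGLH_n$ with $A\notin Q$. Theorem~\ref{cert} gives a suitable certificate with $A\in\Phi\setminus t_r$. We may assume that it is in $J$. Suppose $\T\vdash\alpha(A)$. By Lemma~\ref{embed}, $\T\vdash(s_r\to\theta(A))^S$. By (C2), $K_r,r\nVdash s_r\to\theta(A)$. So $r$ has a refutation by Lemma~\ref{refute}, and $h$ leaves the node $0$. This contradicts Lemma~\ref{stay}. If $\T$ defines propositional truth, then $J$, and hence $\alpha$, does not depend on $A$.
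\end{proof}

\subsection{The Solovay function}
Make the frames in $J$ disjoint, and add a node $0$ whose modal children are their roots. We define a primitive recursive function $h$ that walks up this tree, and let $S_w$ be the sentence $\exists k\,(h(k)=w)$. As usual, the self-reference is handled by the recursion theorem.

A \emph{refutation} of a node $v\neq0$ consists of $\Sigma_1$-sentences $\rho_u$, one for each $u$ with $v\pce u$, together with $\T$-proofs of $\rho_v$ and of all the sentences
\begin{equation}\label{ref}
\rho_u\wedge S_u\ \to\bigvee_{z\text{ child of }u}S_z\ \vee\bigvee_{z\text{ plain child of }u}\rho_z\qquad(v\pce u).
\end{equation}
Put $h(0):=0$. After its first move, $h$ always \emph{holds} a refutation of the last node that it entered by a modal edge. Suppose $h(k)=w$.
\begin{enumerate}
\item If some number $\leq k$ codes a refutation of a modal child $v$ of $w$, take the least such number. Put $h(k+1):=v$, and hold that refutation.
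\item Otherwise, suppose that $w$ has a plain child $z$ such that the sentence $\rho_z$ of the refutation held has appeared by stage $k$. Move to the first such $z$, keeping the refutation.
\item Otherwise, stay at $w$.
\end{enumerate}
Since $h$ moves up one edge at a time, $\HA$ proves $\Lambda^S$ for each frame in $J$, and proves that $h$ enters at most one frame. Moreover, for each frame $W$, $\PA+S_r$ proves that $h$ has a limit in $W$.

In the next three lemmas, fix a certificate in $J$.

\begin{lemma}\label{refute}
Let $\chi$ be a $W$-formula with $K_v,v\nVdash\chi$. Then $\Base$ proves: if $\T\vdash\chi^S$, then $v$ has a refutation.
\end{lemma}
\begin{proof}
For $u$ in $K_v$, let $P_u$ be the conjunction of the subformulas of $\chi$ forced at $u$, and let $N_u$ be the disjunction of the others. Put
\[ R_u:=P_u\to N_u,\qquad C_u:=\bigvee_{z\text{ child of }u}s_z\vee\bigvee_{z\text{ plain child of }u}R_z,\qquad G_u:=\bigvee_{z\text{ plain child of }u}P_z. \]
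We claim that
\begin{equation}\label{dJ}
\IPC\vdash\Lambda\wedge R_u\wedge s_u\to((C_u\to G_u)\to C_u).
\end{equation}
Otherwise, some point $x$ of a labelled model forces $R_u$, $s_u$ and $C_u\to G_u$, but not $C_u$. We show that every $y\geq x$ with $y\nVdash C_u$ forces the same subformulas of $\chi$ as $u$ does in $K_v$. For $y=x$ this contradicts $x\Vdash R_u$.

Such a $y$ has label $u$, which settles the letters. The only nontrivial induction step is that for $E\to F$. Suppose $u\Vdash E\to F$, and let $y'\geq y$ force $E$. If $y'\nVdash C_u$, then $y'\Vdash F$ by the induction hypothesis. If $y'\Vdash C_u$, then $y'$ forces some $P_z$, which has $E\to F$ as a conjunct. Now suppose $u\nVdash E\to F$. If $u\Vdash E$ and $u\nVdash F$, use the induction hypothesis. If not, some plain child $z$ fails to force $E\to F$. Then $E\to F$ implies $R_z$, and hence $C_u$, so $y\nVdash E\to F$. This proves \eqref{dJ}.

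Reason in $\Base$ and assume $\T\vdash\chi^S$. Going up $K_v$, we find $\rho_u$ with $\T\vdash\rho_u\to R_u^S$. Since $\chi$ implies $R_v$, take $\rho_v:=\top$. Given $\rho_u$, \eqref{dJ} lets us apply $\Split$ with $\sigma:=\rho_u\wedge S_u$, $\kappa:=C_u^S$ and $\gamma:=G_u^S$. We obtain sentences $\rho_z$, for the plain children $z$, such that $\T$ proves \eqref{ref} and $\rho_z\to(G_u\to R_z)^S$. Finally, $G_u\to R_z$ implies $R_z$, because $P_z$ implies $G_u$.
\end{proof}

\begin{lemma}\label{limit}
For $u\in W$, $\Base$ proves: if $u$ is the limit of $h$, then $\T\vdash\bigvee_{u\R y}S_y$.
\end{lemma}
\begin{proof}
Reason in $\Base$, and call the disjunction $D$. Let $v\pce u$ be the last node entered by a modal edge, and let $(\rho_z)$ be the refutation taken then. By $\Sigma_1$-completeness, $\T$ proves $S_u$, and proves that $h$ entered $v$ with this refutation. Also $\T\vdash\rho_u$: if $u=v$, the refutation contains a proof, and otherwise $\rho_u$ is true.

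It remains to show $\T\vdash\rho_z\wedge S_z\to D$ for $u\pce z$. We use induction from the leaves downwards. Reason in $\T$ and assume $\rho_z\wedge S_z$. By \eqref{ref}, either $h$ visits a child of $z$, or $\rho_y$ holds for a plain child $y$ of $z$. In the second case $h$ cannot stay at $z$ once $\rho_y$ has appeared. So in both cases $h$ visits some child $y$ of $z$. If $y$ is a modal child, then $u\R y$ and $D$ holds. If it is a plain child, then $h$ moved there because $\rho_y$ had appeared. Hence $\rho_y\wedge S_y$, and $D$ follows by the induction hypothesis.
\end{proof}

\subsection{The interpretation}
Use the index $j$ for the components of $j\in J$, and put $\theta_j(a):=\bot$ for variables $a\notin\Phi_j$. For variables $a$ and parameters $p$, define
\[ \alpha(a):=\exists j\in J\,\big(S_{r_j}\wedge{\sf Tr}(\ulcorner\theta_j(a)^S\urcorner)\big),\qquad \alpha(p):=\exists j\in J\,\exists w\in W_j\,(S_w\wedge p\in t_w). \]
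If $J$ is a singleton, we simply take $\alpha(a):=\theta(a)^S$, and ${\sf Tr}$ is not needed.

\begin{lemma}\label{embed}
For $B\in\Phi$, the sentence $S_r\to(\alpha(B)\lr\theta(B)^S)$ is provable in $\T$. For boxed $B$ it is also true.
\end{lemma}
\begin{proof}
We use induction on $B$. Atoms are covered by the fact that $h$ enters at most one frame, and the connectives are immediate. For $\Box B$, the sentence is a conjunction of two implications between $\Sigma_1$-sentences. So by \eqref{transfer} we may reason in $\Base$.

Assume $S_r$, and let $u\in W$ be the limit of $h$. By (C1), $\theta(\Box B)^S$ holds iff $\Box B\in t_u$. Since $\T\vdash S_r$, the induction hypothesis shows that $\alpha(\Box B)$ holds iff $\T\vdash\theta(B)^S$.

If $\Box B\in t_u$, then $\T\vdash\theta(B)^S$ by Lemma~\ref{limit} and (C3). If $\Box B\notin t_u$, then (C4) and (C2) give a modal child $v$ of $u$ with $K_v,v\nVdash\theta(B)$. This child has no refutation, since $h$ stays at $u$. So $\T\nvdash\theta(B)^S$ by Lemma~\ref{refute}.
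\end{proof}

\begin{lemma}\label{stay}
In the standard model, $h$ stays at $0$.
\end{lemma}
\begin{proof}
Suppose $S_r$ is true for some certificate in $J$. If $n$ is finite, then $n\geq1$ and $\Box^n\bot\in t_r$. By Lemma~\ref{embed}, $\Box_\T^n\bot$ is true. So $\T\vdash\Box_\T^{n-1}\bot$, contrary to the minimality of $n$.

Let $n=\infty$, and let $d(w)$ be the largest number of modal edges on a path going up from $w$. By induction on $d(w)$, Lemma~\ref{limit} and \eqref{transfer} show that $\Base$ and $\T$ prove $S_w\to\Box_\T^{d(w)+1}\bot$. For $w=r$ this gives $\T\vdash\Box_\T^{d(r)}\bot$, again a contradiction.
\end{proof}

\section{Provability logic of $\CZF$: the splitting rule}\label{sec-set}
This section verifies the hypothesis of Theorem~\ref{compl} for the theories in $\Fam$. Fix $\kappa$ and $\gamma$. Let $z$ be a fresh variable, and put
\[ \beta:=\exists y\,(y\in z),\qquad \Theta:=\tau\vee(\beta\to\varphi_1)\vee\dots\vee(\beta\to\varphi_m). \]
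Let $\IP$ be the schema $(\beta\to\exists y\,\psi)\to\exists y\,(\beta\to\psi)$, universally closed in all variables except $z$.

\begin{theorem}\label{setsplit}
For every $\T\in\Fam$, we have $\PA\vdash\Split$. In particular, $\T$ is splitting.
\end{theorem}
\begin{proof}
Assume the premise of the rule. Then $\T+\sigma\in\Fam$ proves $(\kappa\to\gamma)\to\kappa$. Apply Lemmas~\ref{glue} and~\ref{extract} below to $\T+\sigma$, and replace the resulting $\rho_i$ by $\sigma\wedge\rho_i$. Both lemmas are proved by primitive recursive transformations of derivations. Their correctness is shown by induction on formulas and derivations, uniformly in $\sigma$, and $\PA$ carries out these inductions. Being $\Pi_2$, $\Split$ is then also provable in $\HA$, and hence in $\T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Every $\T\in\Fam$ defines propositional truth. Apply Theorems~\ref{setsplit} and~\ref{compl}.
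\end{proof}

\begin{lemma}[\textbf{First step}]\label{glue}
If $\T\in\Fam$ and $\T\vdash(\kappa\to\gamma)\to\kappa$, then $\T+\IP\vdash(\beta\to\gamma)\to\Theta$.
\end{lemma}

\begin{lemma}[\textbf{Second step}]\label{extract}
If $\T\in\Fam$ and $\T+\IP\vdash(\beta\to\gamma)\to\Theta$, then there are $\Sigma_1$-sentences $\rho_i$ with $\T\vdash\tau\vee\bigvee_i\rho_i$ and $\T\vdash\rho_i\to(\gamma\to\varphi_i)$.
\end{lemma}

In Sections~\ref{sec-cond}--\ref{sec-axioms} we work inside $\T+\IP$. Statements about an arbitrary formula are schemata. The general pattern is that of forcing over $\CZF$, for which see \citep{Gambino}. Our order relation need not be a set, so we verify the axioms directly.

\subsection{Conditions}\label{sec-cond}
A \emph{truth value} is a set $\eta\subseteq\{0\}$. We also write $\eta$ for the statement $0\in\eta$. Call $\eta$ \emph{low} if $\eta\to\Theta$. A property holds \emph{eventually} if there is a low $\varepsilon$ such that it holds for all low $\eta\supseteq\varepsilon$. The union of a set of low truth values is low. So Strong Collection gives, for every set $I$:
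\begin{equation}\label{event}
\text{if for each $i\in I$ the property $P_i$ holds eventually, then $\forall i\in I\,P_i$ holds eventually.}
\end{equation}
We define a class $\PP$ of \emph{conditions}, containing $\top$ and $e$, and a truth value $p(\eta)$ for each $p\in\PP$ and each truth value $\eta$. There are three cases.
\begin{itemize}
\item[(a)] $\T$ has Full Separation. Let $\PP$ be a two-element set $\{\top,e\}$, with $\top(\eta):=1$ and $e(\eta):=\eta$. Let $\wedge$ be the minimum for $e<\top$.
\item[(b)] $\T$ has Powerset but not Full Separation. Let $\Omega$ be the set of truth values, let $\PP:=\{p\subseteq\Omega:1\in p\}$, and let $p(\eta)$ be the truth value of $\eta\in p$. Put $\top:=\Omega$ and $e:=\{1\}$. For $X\subseteq\PP$ put $\bigwedge X:=\{\eta\in\Omega:\forall p\in X\ \eta\in p\}$, and put $(p\Rightarrow q):=\{\eta\in\Omega:\eta\in p\to\eta\in q\}$.
\item[(c)] $\T$ has neither. Every set is a condition. By $\in$-recursion, $p(\eta)$ is the truth value of
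\[ \forall y\in p\ (y(\eta)\to\eta). \]
Put $\top:=\emptyset$, $e:=\{\emptyset\}$, $\bigwedge X:=\bigcup X$ and $(p\Rightarrow q):=\{p\cup y:y\in q\}$.
\end{itemize}
In every case $\top(\eta)$ holds, $e(\eta)\lr\eta$, and $\eta\to p(\eta)$. In cases (b) and (c),
\[ (\textstyle\bigwedge X)(\eta)\lr\forall p\in X\ p(\eta),\qquad (p\Rightarrow q)(\eta)\lr(p(\eta)\to q(\eta)). \]
Define $p\leq q$ iff $p(\eta)\to q(\eta)$ holds eventually.

\begin{lemma}\label{order}
The relation $\leq$ is a preorder with greatest element $\top$, least element $e$ and binary meets. We have $\top\leq e$ iff $\Theta$. In cases (b) and (c), $\bigwedge X$ is a greatest lower bound of the set $X$, and $p\wedge q\leq s$ iff $p\leq(q\Rightarrow s)$.
\end{lemma}
\begin{proof}
If $\varepsilon$ witnesses $\top\leq e$, then taking $\eta=\varepsilon$ gives $\varepsilon$, and hence $\Theta$. If $\Theta$ holds, then $\varepsilon=1$ is a witness. The statement on $\bigwedge X$ follows from \eqref{event}. The rest follows from the pointwise equivalences above.
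\end{proof}

\subsection{Forcing}
A \emph{name} is, inductively, a set of pairs $\pair{q,c}$ with $q\in\PP$ and $c$ a name. Put $a^\circ:=\{c^\circ:c\in\ran a\}$ and $\check x:=\{\pair{\top,\check y}:y\in x\}$, so that $\check x^\circ=x$. For a formula $\psi$ with names as parameters, define $\psi^\circ$ as before. Write $p\models\psi$ for ``$p\leq e$ and $\beta\to\psi^\circ$''. Define:
\[
\begin{array}{lcl}
p\Vdash a\in b&\text{iff}&p\models a\in b,\text{ or }p\leq q\text{ and }p\Vdash a=c\text{ for some }\pair{q,c}\in b;\\
p\Vdash a=b&\text{iff}&p\wedge q\Vdash c\in b\text{ for all }\pair{q,c}\in a,\text{ and }p\wedge q\Vdash c\in a\text{ for all }\pair{q,c}\in b;\\
p\Vdash\bot&\text{iff}&p\models\bot;\\
p\Vdash\psi\wedge\chi&\text{iff}&p\Vdash\psi\text{ and }p\Vdash\chi;\\
p\Vdash\psi\vee\chi&\text{iff}&p\models\psi\vee\chi,\text{ or }p\Vdash\psi,\text{ or }p\Vdash\chi;\\
p\Vdash\psi\to\chi&\text{iff}&\text{every }q\leq p\text{ that forces }\psi\text{ forces }\chi;\\
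p\Vdash\forall x\,\psi&\text{iff}&p\Vdash\psi(a)\text{ for every name }a;\\
p\Vdash\exists x\,\psi&\text{iff}&p\Vdash\psi(a)\text{ for some name }a.
\end{array}
\]
The atomic clauses form an inductive definition of a class, in which each rule has a set of premises. A formula is \emph{forced} if $\top$ forces it.

\begin{lemma}\label{logic}
\begin{enumerate}
\item If $q\leq p$ and $p\Vdash\psi$, then $q\Vdash\psi$.
\item If $p\leq e$, then $p\Vdash\psi$ iff $\beta\to\psi^\circ$.
\item If $p\Vdash\psi$, then $\beta\to\psi^\circ$.
\item The formulas forced by $p$ are closed under intuitionistic predicate logic with equality.
\end{enumerate}
\end{lemma}
\begin{proof}
Item 1 is a direct induction. For item 2, first treat $a=b$ by induction on $a$, for all $b$, using Extensionality and the symmetry of the clause. The case $a\in b$ follows. Then use induction on $\psi$. The quantifier steps use that every set has a name, and the step for $\exists$ uses $\IP$. Item 3 follows, since $e\leq p$.

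For item 4, the clauses are those of Kripke semantics, apart from the alternatives $p\models\cdots$. These arise only when $p\leq e$, and for such $p$ closure under logic follows from item 2. So the usual soundness proof applies.

For equality, symmetry is built in, and reflexivity follows by induction on names. For transitivity, let $p\Vdash a=b$ and $p\Vdash b=c$, and use induction on $b$. Let $\pair{q,a'}\in a$ and $p':=p\wedge q$. Unfolding the clauses twice, either $p'\leq e$, or there are $b'\in\ran b$ and $\pair{s,c'}\in c$ such that $p'\leq s$ and $p'$ forces $a'=b'$ and $b'=c'$. In the first case $p'\Vdash a'\in c$ by items 2 and 3, and in the second by the induction hypothesis. The other inclusion is symmetric. Compatibility of equality with $\in$ follows from transitivity by the same case distinction.
\end{proof}

Let $|\beta|$ be the truth value of $\beta$, which exists by Bounded Separation. For a name $a$, Exponentiation gives the name
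\[ a^\sharp:=a\cup\{\pair{e,\textstyle\bigcup\ran f}: f\colon|\beta|\to\ran a\}. \]
If $\beta$ holds, then $\bigcup\ran f=f(0)\in\ran a$. Hence $q\Vdash c\in a$ for every $\pair{q,c}\in a^\sharp$.

\begin{lemma}\label{bounded}
\begin{enumerate}
\item $p\Vdash\forall x\in a\,\psi$ iff $p\wedge q\Vdash\psi(c)$ for all $\pair{q,c}\in a$.
\item $p\Vdash\exists x\in a\,\psi$ iff $p\leq q$ and $p\Vdash\psi(c)$ for some $\pair{q,c}\in a^\sharp$.
\end{enumerate}
\end{lemma}
\begin{proof}
One direction of each item follows from $q\Vdash c\in a$.

Assume the right side of item 1, and let $p'\leq p$ force $d\in a$. If this is witnessed by a member of $a$, then $p'\Vdash\psi(d)$ by the equality laws. If $p'\models d\in a$, note that $\beta\to\forall x\in a^\circ\,\psi^\circ$ by Lemma~\ref{logic}.3, and apply Lemma~\ref{logic}.2.

For item 2, let $p\Vdash d\in a\wedge\psi(d)$. Again only the case $p\models d\in a$ needs attention. Then $\beta\to\exists c\in\ran a\ \psi^\circ(c^\circ)$. By $\IP$ there is a set $c$ with $\beta\to(c\in\ran a\wedge\psi^\circ(c^\circ))$. Put $f:=|\beta|\times\{c\}$. If $\beta$ holds, the name $\bigcup\ran f$ equals $c$. So $p\Vdash\psi(\bigcup\ran f)$ by Lemma~\ref{logic}.2.
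\end{proof}

Put $\val\psi:=\{p:p\Vdash\psi\}$. A class of conditions is \emph{set-generated} if it equals $\dn X:=\{p:\exists s\in X\ p\leq s\}$ for some set $X\subseteq\PP$. The following lemma is the reason for our choice of $\PP$.

\begin{lemma}\label{small}
If $\psi$ is bounded, then $\val\psi$ is set-generated. In case (a) this holds for all $\psi$.
\end{lemma}
\begin{proof}
In case (a), $\val\psi$ is a set. Consider cases (b) and (c). If $\mathcal X=\dn X$, then the class $(q\Rightarrow\mathcal X):=\{p:p\wedge q\in\mathcal X\}$ is generated by $\{q\Rightarrow s:s\in X\}$.

Let $(\mathcal X_i)_{i\in I}$ be set-generated classes, indexed by a set. By Strong Collection, collect generating sets, and let $X_i$ be the union of those collected for $i$. Then $i\mapsto X_i$ is a function and $\mathcal X_i=\dn X_i$. The set $X:=\bigcup_iX_i$ generates $\bigcup_i\mathcal X_i$.

For $\bigcap_i\mathcal X_i$, apply Subset Collection to $I$, $X$ and the formula ``$s\in X_i$ and $p\leq s$'', with parameter $p$. Call the resulting set $\mathcal C$. We claim that
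\[ \{\textstyle\bigwedge d: d\in\mathcal C,\ d\subseteq X,\ \text{and $d$ meets every }X_i\} \]
generates the intersection. Its members lie in every $\mathcal X_i$. Conversely, if $p$ lies in every $\mathcal X_i$, then some $d\in\mathcal C$ meets every $X_i$ and consists of members of $X$ above $p$. Then $p\leq\bigwedge d$ by Lemma~\ref{order}.

Now, if $\val\psi=\dn X$, we have
\begin{gather*}
\val\bot=\dn\{e:\neg\beta\},\qquad \val{\psi\vee\chi}=\val\psi\cup\val\chi\cup\dn\{e:\beta\to(\psi\vee\chi)^\circ\},\\
\val{\psi\wedge\chi}=\val\psi\cap\val\chi,\qquad \val{\psi\to\chi}=\bigcap_{s\in X}(s\Rightarrow\val\chi),\\
\val{\forall x\in a\,\chi}=\bigcap_{\pair{q,c}\in a}(q\Rightarrow\val{\chi(c)}),\qquad \val{\exists x\in a\,\chi}=\bigcup_{\pair{q,c}\in a^\sharp}(\dn\{q\}\cap\val{\chi(c)}).
\end{gather*}
For bounded formulas, the subsets of $\{e\}$ occurring here exist by Bounded Separation. It remains to treat the atomic formulas. By definition,
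\begin{gather*}
\val{a\in b}=\dn\{e:\beta\to a^\circ\in b^\circ\}\cup\bigcup_{\pair{q,c}\in b}(\dn\{q\}\cap\val{a=c}),\\
\val{a=b}=\bigcap_{\pair{q,c}\in a}(q\Rightarrow\val{c\in b})\cap\bigcap_{\pair{q,c}\in b}(q\Rightarrow\val{c\in a}).
\end{gather*}
So $\val{a=b}$ is set-generated by induction on $a$, for all $b$, and then so is $\val{a\in b}$.
\end{proof}

\subsection{First step: the axioms are forced}\label{sec-axioms}
We use Lemmas~\ref{logic} and~\ref{bounded} without further mention.

\begin{lemma}\label{czf}
The axioms of $\CZF$ are forced. So are Full Separation and Powerset, if $\T$ has them.
\end{lemma}
\begin{proof}
\emph{Extensionality} follows from the clause for equality. \emph{Pairing} is witnessed by $\{\top\}\times\{a,b\}$, and \emph{Union} by $\{\top\}\times\bigcup_{c\in\ran a}\ran c$. For \emph{Infinity}, $\check0$ is forced to be empty and $(k+1)^{\vee}$ is forced to be the successor of $\check k$, so $\check\omega$ is a witness. \emph{Set Induction} follows by induction on names.

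\emph{Separation.} For $w=\pair{q,c}\in a$, let $X_w$ generate $\dn\{q\}\cap\val{\psi(c)}$. As in Lemma~\ref{small}, we may take $w\mapsto X_w$ to be a function. The name $\{\pair{s,c}:w=\pair{q,c}\in a,\ s\in X_w\}$ is forced to be $\{x\in a:\psi(x)\}$.

\emph{Strong Collection.} Let $p\Vdash\forall x\in a\,\exists y\,\psi$. For each $\pair{q,x}\in a$ there is a pair $\pair{q,y}$, with the same $q$, such that $y$ is a name and $p\wedge q\Vdash\psi(x,y)$. Apply Strong Collection to this relation between pairs. The resulting set $b$ is a name, and $p\Vdash\psi[a,b]$.

\emph{Subset Collection.} Given names $a,b$, put $X:=\dom a\times\ran b^\sharp$. Consider the relation that links $\pair{q,x}\in a$ to $\pair{q,y}\in X$ when $p\wedge q\Vdash\psi(x,y,u)$. Apply Subset Collection to $a$, $X$ and this relation, with parameter $\pair{p,u}$, to get a set $\mathcal C$. Put $c:=\{\pair{\top,d\cap X}:d\in\mathcal C\}$. If $p\Vdash\forall x\in a\,\exists y\in b\,\psi(x,y,u)$, then the relation is total on $a$. So some $d\in\mathcal C$ is a subset of $X$ with $p\Vdash\psi[a,d]$, and $d\in c$ is forced.

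\emph{Powerset.} Here $\PP$ is a set. For every name $b$, the Separation name for $a\cap b$ is a subset of $\PP\times\ran a$. Hence $\{\pair{\top,d}:d\subseteq\PP\times\ran a\}$ is forced to contain all subsets of $a$.
\end{proof}

\begin{lemma}\label{arith}
Every true $\Pi_2$-sentence is forced. If $p\Vdash\tau$, then $p\leq e$ or $\tau$ holds.
\end{lemma}
\begin{proof}
By Lemma~\ref{czf}, $\check\omega$ is forced to be $\omega$, and the axioms of $\HA$ are forced. By the successor axioms and the recursion equations, true equations and true inequations about numbers $k$ are forced for the names $\check k$. The first claim follows. Now let $\tau=\exists k\,\delta(k)$ and $p\Vdash\tau$. Then $p\leq e$, or $p\Vdash\delta(\check k)$ for some $k$. In the latter case, either $\delta(k)$ holds, or $p\Vdash\bot$ and again $p\leq e$.
\end{proof}

\begin{lemma}\label{choice}
Each of ${\sf AC}_\omega$, ${\sf DC}$, ${\sf RDC}$ and ${\sf REA}$ is forced, if $\T$ has it.
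\end{lemma}
\begin{proof}
\emph{Choice.} Let $(c_k)_{k\in\omega}$ be a sequence of names, and let $o_k$ be the canonical name of the ordered pair of $\check k$ and $c_k$. Since $\check k\neq\check l$ is forced for $k\neq l$, the name $\{\pair{\top,o_k}:k\in\omega\}$ is forced to be a function on $\omega$ with values $c_k$. So it suffices to choose sequences of names at a fixed condition $p$. For ${\sf AC}_\omega$ and ${\sf RDC}$, the clause for $\exists$ lets us do this by the same axiom.

For ${\sf DC}$, let $p$ force $x_0\in a$ and $\forall x\in a\,\exists y\in a\,\psi$. There is $\pair{q_0,c_0}\in a^\sharp$ with $p\leq q_0$ and $p\Vdash c_0=x_0$. For each $\pair{q,c}\in a^\sharp$ there is $\pair{q',c'}\in a^\sharp$ with $p\wedge q\leq q'$ and $p\wedge q\Vdash\psi(c,c')$. Now ${\sf DC}$ on the set $a^\sharp$ gives a sequence $\pair{q_k,c_k}$. By induction $p\leq q_k$, and so $p\Vdash\psi(c_k,c_{k+1})$.

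\emph{${\sf REA}$.} Given a name $a$, take a regular $Z_0$ containing $a$, $2$ and $|\beta|$. We first close it under certain unions. Define \emph{codes} inductively: if $u$ is a set of codes, then $\pair{0,u}$ and $\pair{1,u}$ are codes. Their values are
\[ \nu\pair{0,u}:=\{\nu(v):v\in u\},\qquad \nu\pair{1,u}:=\textstyle\bigcup\{\nu(v):v\in u\}. \]
Being a code, like being a name, has a truth value defined by recursion. So $Z:=\{\nu(v):v\in Z_0\text{ a code}\}$ is a set. It is transitive, by induction on codes. It includes $Z_0$, by $\in$-induction and regularity of $Z_0$. Regularity of $Z_0$ also shows that $\bigcup\ran f\in Z$ for every $f\colon|\beta|\to Z$: collect codes of the values of $f$ in some $u\in Z_0$, and take $\pair{1,u}$.

To see that $Z$ is regular, we show by induction on a code $\pair{i,u}\in Z_0$: if $R$ is total from $\nu\pair{i,u}$ to $Z$, then $R[\nu\pair{i,u},\nu(w)]$ for some code $w\in Z_0$. For each $v\in u$ there is a code $v'\in Z_0$ such that $R(\nu(v),\nu(v'))$ if $i=0$, and such that $R[\nu(v),\nu(v')]$ if $i=1$. The latter uses the induction hypothesis. Collect these $v'$ in some $u'\in Z_0$ by regularity, and take $w:=\pair{i,u'}$.

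Let $A:=\{\pair{\top,c}:c\in Z\text{ a name}\}$. It is forced to be transitive and to contain $a$, and $\ran A^\sharp\subseteq Z$. Let $c\in\ran A$ and $p\Vdash\forall x\in c\,\exists y\in A\,\psi$. For each $\pair{q,x}\in c$ there is a name $y\in Z$ with $p\wedge q\Vdash\psi(x,y)$, and then $\pair{q,y}\in Z$. Regularity of $Z$ collects these pairs in a name $b\in Z$. Then $b\in A$ is forced and $p\Vdash\psi[c,b]$. So $A$ is forced to be regular.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{glue}]
We claim that $p\Vdash\kappa$ implies $p\leq e$. By the clause for $\vee$, either $p\leq e$ or $p$ forces a disjunct of $\kappa$. If $p\Vdash\tau$, then $p\leq e$ or $\tau$, by Lemma~\ref{arith}. If $p\Vdash\varphi_i$, then $\beta\to\varphi_i$. So $p\leq e$ or $\Theta$, and $\Theta$ gives $p\leq\top\leq e$ by Lemma~\ref{order}.

Assume $\beta\to\gamma$. Then every $p\leq e$ forces $\gamma$, so the claim shows that $\kappa\to\gamma$ is forced. By Lemmas~\ref{czf}--\ref{choice}, every theorem of $\T$ is forced, and hence so is $\kappa$. By the claim $\top\leq e$, which gives $\Theta$.
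\end{proof}

\subsection{Second step: extracting $\Sigma_1$-sentences}
We run one realizer with two values of $z$. The first shows that the computation terminates, and the second shows that its result is correct if $\gamma$ holds.

\begin{proof}[Proof of Lemma~\ref{extract}]
First we extend Theorem~\ref{rathjen} to all of $\Fam$. It suffices to realize a $\Pi_2$-sentence $\forall u\,(u\in\omega\to\exists v\,(v\in\omega\wedge\delta(u,v)))$ by a fixed program, assuming that the sentence holds. Iterate realizers of the theorems saying that $\omega$ contains $0$ and is closed under successor. By (R1), this gives a recursive $g$ such that each $g(k)$ realizes $c\in\omega$ for some r-name $c$ with $c^\circ=k$. Given a realizer $f$ of $u\in\omega$, apply a realizer of the decidability of $\delta$ to $f$ and $g(k)$, for $k=0,1,\dots$. By (R1), the answer is positive exactly when $\delta(u^\circ,k)$ holds. So the search ends and returns the required realizers.

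By hypothesis, $\T\vdash\forall z\,(H(z)\to\Theta(z))$, where $H$ is the conjunction of $\beta\to\gamma$ and finitely many instances of $\IP$. Let $t$ realize this sentence, provably in $\T$. We now reason in $\T$.

For $j\in\{0,1\}$, consider the r-name $z_j:=\pair{j,\emptyset}$. By (R2), $\beta(z_j)$ has no realizer, while $\beta(z_j)^\circ$ holds iff $j=1$. By (R4), every number realizes $\beta(z_j)\to\psi$, provided that $(\beta(z_j)\to\psi)^\circ$ holds.

Each instance of $\IP$ is true for $z=j$, since $\beta$ is then decidable. It is realized at $z_j$ by the constant function $0$. Indeed, if $\beta(z_j)\to\exists y\,\psi$ has a realizer, then by (R1) there is a set $y$ with $\beta(z_j)^\circ\to\psi^\circ(y)$. So $0$ realizes $\beta(z_j)\to\psi(\pair{y,\emptyset})$, and (R5) applies.

Hence there is a number $f_H$, computed from the form of $H$, that realizes $H(z_0)$, and also realizes $H(z_1)$ if $\gamma$ holds. Therefore $t\cdot f_H$ is defined and realizes $\Theta(z_0)$. If $\gamma$ holds, the same number realizes $\Theta(z_1)$. This number selects one of the $m+1$ disjuncts.

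Let $\rho_i$ be the $\Sigma_1$-sentence saying that $t\cdot f_H$ is defined and selects $\beta\to\varphi_i$. If $\tau$ is selected, then $\tau$ holds by (R1). So $\tau\vee\bigvee_i\rho_i$ holds. If $\rho_i$ and $\gamma$ hold, then $\beta(z_1)\to\varphi_i$ is realized, and $\varphi_i$ follows by (R1).
\end{proof}

\subsection{The case of $\HA$, and further questions}
For completeness, we recall why $\HA$ is splitting. The argument is essentially that of de Jongh and Visser \citep{Visser02}. With Theorem~\ref{compl}, it recovers the main theorem of \citep{PLHA}.

\begin{lemma}
$\HA$ is splitting.
\end{lemma}
\begin{proof}
Assume the premise of the rule. Put $\Theta':=\tau\vee\bigvee_i(\gamma\to\varphi_i)$ and $\psi^\dagger:=\Theta'\wedge(\gamma\to\psi)$. Let the translation $*$ commute with $\wedge$ and $\forall$, let $\psi^*:=\psi\vee\psi^\dagger$ for atomic $\psi$ and for $\bot$, and put
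\begin{gather*}
(\psi\vee\chi)^*:=\psi^*\vee\chi^*\vee(\psi\vee\chi)^\dagger,\qquad (\exists x\,\psi)^*:=\exists x\,\psi^*\vee(\exists x\,\psi)^\dagger,\\
(\psi\to\chi)^*:=(\psi^*\to\chi^*)\wedge(\gamma\to(\psi\to\chi)).
\end{gather*}
By induction, $\HA$ proves $\psi^\dagger\to\psi^*$ and $\psi^*\to(\gamma\to\psi)$. As in Lemma~\ref{logic}, it follows that $*$ preserves logic. It also preserves induction, the basic axioms and $\sigma$. Moreover $\kappa^*\to\Theta'$ and $\Theta'\to\gamma^*$ are provable, and hence so is $(\kappa\to\gamma)^*$. Therefore $\HA+\sigma$ proves $\kappa^*$, and so $\Theta'$.

Number realizability with truth \citep{Troelstra} now gives a program that, provably in $\HA+\sigma$, halts and selects a true disjunct of $\Theta'$. Let $\rho_i$ say that $\sigma$ holds and the program selects $\gamma\to\varphi_i$. All these transformations of proofs are verified in $\PA$.
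\end{proof}

Rathjen's theorem covers two further axioms, Markov's principle and the Presentation Axiom. Theorem~\ref{main} does not extend to the first, since Markov's principle proves $\neg\neg\Box_\T\bot\to\Box_\T\bot$, while $\HA$ does not prove the corresponding sentence about itself. We do not know whether it extends to the second.

\begin{question}
Is $\CZF$ with the Presentation Axiom splitting? Is its provability logic $\iGLH$?
\end{question}

\end{document}
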